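\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bc}{\bar c}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\e{\varepsilon}

\begin{document}

\title[Metrics determined by their Ricci tensor]
{Non-Einstein metrics determined by their Ricci tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By theorems of Hamilton and DeTurck--Koiso, a positive Einstein metric of non-negative sectional curvature on a closed manifold is essentially determined by its Ricci tensor. We prove global uniqueness without the Einstein condition. In every dimension, a metric with $5/8$-pinched curvature operator is determined up to scaling by its Ricci tensor, among all Riemannian metrics. In dimensions $n\not\equiv 3\pmod 4$ it suffices that $\Ric>\frac{n-2}{2}\Lambda$, where $\Lambda$ is the largest eigenvalue of the curvature operator, and this constant is optimal for even $n$. We also show that on a Fano manifold, any Riemannian metric which has the Ricci tensor of a Ricci-positive K\"ahler metric is K\"ahler.
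\end{abstract}

\maketitle

\section{Introduction}

The prescribed Ricci curvature problem asks for the metrics $g$ with $\Ric_g=T$, where $T$ is a given symmetric tensor. Surveys can be found in \cite[Chapter 5]{Besse} and \cite{ButtsworthPulemotov}. DeTurck \cite{DeTurck} solved the equation locally when $T$ is non-degenerate. On a closed manifold, the first global uniqueness theorem is due to Hamilton \cite{Hamilton}: a metric with the Ricci tensor of the round sphere is a multiple of the round metric. DeTurck--Koiso \cite{DeTurckKoiso} extended this to positive Einstein metrics of non-negative sectional curvature, whose Ricci tensor determines the Levi-Civita connection. They also proved that if $T$ is positive definite, then $cT$ is not a Ricci tensor for large $c$. The uniqueness problem which they considered can be stated as follows.

\begin{ques}\label{q:unique}
Let $(M,g_0)$ be a closed manifold with $\Ric_{g_0}>0$. Under which conditions on $g_0$ does $\Ric_g=\Ric_{g_0}$ force $g$ to be a constant multiple of $g_0$?
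\end{ques}

The argument in \cite{Hamilton,DeTurckKoiso}, see also \cite{Stepanov}, applies the Bochner formula to the identity map $(M,g)\to(M,T)$, which is harmonic by the Bianchi identity. It ends by showing that this map is totally geodesic, and so it only reaches metrics with parallel Ricci tensor. The other uniqueness theorems in the literature that we know of restrict the competitor $g$. It is taken to be close to $g_0$, conformal to $g_0$ \cite{Xu}, or invariant under a large group \cite{ButtsworthPulemotov,LauretWill}. Calabi's uniqueness theorem is also of this type, since it compares K\"ahler metrics only. This leads to a second question.

\begin{ques}\label{q:kahler}
Let $(M,J,g_0)$ be a closed K\"ahler manifold with $\Ric_{g_0}>0$. Does $\Ric_g=\Ric_{g_0}$ have Riemannian solutions other than the K\"ahler metrics given by Yau's theorem \cite{Yau}?
\end{ques}

Throughout, manifolds are connected and metrics are smooth. The curvature operator of the unit sphere is the identity. Our main result gives conditions for Question~\ref{q:unique} which involve neither the derivatives of $\Ric_{g_0}$ nor any restriction on $g$. Only a traced inequality is needed in place of the equation.

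\begin{thm}\label{thm:main}
Let $(M^n,g_0)$ be a closed manifold with $n\geq3$, and let $\Lambda(x)$ be the largest eigenvalue of its curvature operator at $x$. Suppose that one of the following holds:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $n\not\equiv3\pmod4$ and $\Ric_{g_0}>\frac{n-2}{2}\Lambda\, g_0$ at every point;
\item[(b)] all eigenvalues of the curvature operator lie in $[\frac58,1]$;
\item[(c)] $n=3$ and all sectional curvatures lie in $(\frac14,1]$;
\item[(d)] $n=4$ and the curvature operator is positive;
\item[(e)] $(M,g_0)$ bounds a convex body in $\mathbb{R}^{n+1}$ and $\Ric_{g_0}>0$.
\end{enumerate}
Then every metric $g$ on $M$ with
\begin{equation}\label{eq:hyp}
\scal_g\geq\tr_g\Ric_{g_0}
\end{equation}
is a constant multiple of $g_0$.
\end{thm}

Condition (a) holds, in those dimensions, whenever the curvature operator is positive and pointwise $1/2$-pinched. Its constant cannot be lowered when $n=2m\geq4$. Indeed, the product of unit spheres $\mathbb{S}^m\times\mathbb{S}^m$ has $\Ric=\frac{n-2}{2}\Lambda\,g_0$, and rescaling one factor does not change the Ricci tensor.

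\begin{cor}\label{cor:main}
Let $g_0$ be as in Theorem~\ref{thm:main}. Then
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] the only solutions of $\Ric_g=\Ric_{g_0}$ are the constant multiples of $g_0$;
\item[(ii)] $c\,\Ric_{g_0}$ is not the Ricci tensor of any metric if $c>1$;
\item[(iii)] every diffeomorphism which preserves $\Ric_{g_0}$ is an isometry of $g_0$.
\end{enumerate}
\end{cor}

Parts (i) and (ii) follow by taking traces. Part (iii) follows from (i), since a homothety of a closed manifold is an isometry. Our second result answers Question~\ref{q:kahler}.

\begin{thm}\label{thm:kahler}
Let $(M,J,g_0)$ be a closed K\"ahler manifold with $\Ric_{g_0}>0$. Every Riemannian metric $g$ satisfying \eqref{eq:hyp} is K\"ahler with respect to $J$ and has $\Ric_g=\Ric_{g_0}$. Consequently, the Riemannian solutions of $\Ric_g=\Ric_{g_0}$ correspond bijectively to the K\"ahler classes of $(M,J)$. The solution is unique up to scaling if and only if $b_2(M)=1$.
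\end{thm}

We do not settle Question~\ref{q:unique} for all metrics of positive curvature. We do not know whether the restriction on $n$ in (a) is necessary, and we say nothing about $c<1$ in Corollary~\ref{cor:main}.

The proofs replace the Bochner formula for harmonic maps by the Dirac operator of $g$ twisted with the spinors of $g_0$. This operator was used for scalar curvature comparison by Llarull \cite{Llarull} and Goette--Semmelmann \cite{GS2}. Listing \cite{Listing} proved rigidity under \eqref{eq:hyp} for round spheres of dimension $n\not\equiv3\pmod4$. For other metrics $g_0$, the estimates in \cite{GS2,Listing} involve the maximal area dilation of the identity map, which \eqref{eq:hyp} does not control. There are two new ingredients. Proposition~\ref{prop:algebra} bounds the twisting curvature by $\tr_g\Ric_{g_0}$. In dimensions $4k+3$, where no index is available, Proposition~\ref{prop:odd} uses a distance function to build a path of connections along which this bound persists. Spectral flow was used in a similar way for spheres and convex hypersurfaces by Li--Su--Wang \cite{LiSuWang}, see also B\"ar \cite{Bar}. Theorem~\ref{thm:kahler} is easier. It is a short step from Hitchin's spin$^c$ estimate \cite{Hitchin} and the study of its equality case by Goette--Semmelmann \cite{GS1}.

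\section{Estimate of the twisting curvature}\label{sec:algebra}

We write $R_{ijkl}$ for the components of an algebraic curvature tensor in a $g_0$-orthonormal frame $\{e_i\}$ with dual coframe $\{e^i\}$. Our convention is that $R_{ijij}$ is a sectional curvature, so that $\Ric(R)_{ij}=\sum_kR_{ikjk}$. We regard $R$ as an operator on $\Lambda^2$, and denote by $I$ the curvature tensor of the unit sphere.

\begin{defn}\label{def:adm}
An algebraic curvature tensor is admissible if it is a finite sum of tensors of the following two types:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(I)] $(u\wedge v)\otimes(u\wedge v)$ for vectors $u,v$;
\item[(II)] algebraic curvature tensors $R$ with $R\leq\Lambda I$ and $\Ric(R)\geq\frac{n-2}{2}\Lambda\,g_0$ for some $\Lambda\in\mathbb{R}$.
\end{enumerate}
We call $R$ strictly admissible if $R-\e I$ is admissible for some $\e>0$.
\end{defn}

The sums of tensors of type (I) are those of non-negative cosectional curvature in the sense of Petrunin \cite{Petrunin}. Admissible tensors form a convex cone. Every tensor close to $I$ is of type (II), so strict admissibility is an open condition.

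Let $g$ be any metric on $M$, and let $E$ be a Euclidean vector bundle with a metric connection of curvature $F$. In an orthonormal frame $\{\epsilon_a\}$ of $E$ we set $F_{ijab}=\la F(e_i,e_j)\epsilon_b,\epsilon_a\ra$. For $E=(TM,g_0)$ this gives $F_{ijkl}=R_{ijkl}$.

By a \emph{twisted spinor bundle} we mean a bundle $\cE$ with a metric connection and two commuting, parallel, skew-adjoint Clifford actions, $\xi$ of $(T^*M,g)$ and $\bc$ of $E$, whose curvature is the sum of the two spinor curvatures. The model is the tensor product $S_g\otimes S_E$ of the spinor bundles. All inner products on $\cE$ are taken to be real. With $\xi_i=\xi(e^i)$ and $\bc_a=\bc(\epsilon_a)$ we have
\[
\xi_i\xi_j+\xi_j\xi_i=-2g^{ij},\qquad \bc_a\bc_b+\bc_b\bc_a=-2\delta_{ab}.
\]
The Dirac operator $D=\sum_i\xi_i\nabla_{e_i}$ satisfies the Lichnerowicz formula \cite[Theorem II.8.17]{LM}
\begin{equation}\label{eq:lich}
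D^2=\nabla^*\nabla+\frac14\big(\scal_g-\cF(F)\big),\qquad
\cF(F)=\frac12\sum F_{ijab}\,\xi_i\xi_j\bc_a\bc_b .
\end{equation}
When $E$ contains $(TM,g_0)$, we define for each algebraic curvature tensor $R$ the self-adjoint endomorphism
\[
Q(R)=\tr_g\Ric(R)-\cF(R),
\]
which depends linearly on $R$. For $\psi\in\cE_x$ we put
\begin{equation}\label{eq:eta}
\phi=-\frac1n\sum_i\xi_i\bc_i\psi,\qquad \eta_i=\xi_i\psi-\bc_i\phi,\qquad |\eta|^2=\sum_i|\eta_i|^2 .
\end{equation}

\begin{prop}\label{prop:algebra}
Let $\e\geq0$ and suppose that $R-\e I$ is admissible. Then for every metric $g$ and every $\psi\in\cE_x$,
\[
\la Q(R)\psi,\psi\ra\geq n\e|\eta|^2 .
\]
\end{prop}

\begin{proof}
The operators $P_i=\xi_i\bc_i$ (no summation) are self-adjoint. They satisfy $P_i^2=g^{ii}$ and $P_iP_j+P_jP_i=[\xi_i,\xi_j]\bc_i\bc_j$ for $i\neq j$. Hence
\[
Q\big((e_i\wedge e_j)\otimes(e_i\wedge e_j)\big)=g^{ii}+g^{jj}-[\xi_i,\xi_j]\bc_i\bc_j=(P_i-P_j)^2 .
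\]
The orthonormal frame is arbitrary, so $Q\geq0$ on tensors of type (I). Moreover $\bc_i\eta_i=P_i\psi-\frac1n\sum_jP_j\psi$, and therefore
\begin{equation}\label{eq:QI}
\la Q(I)\psi,\psi\ra=\sum_{i<j}|P_i\psi-P_j\psi|^2=n|\eta|^2 .
\end{equation}
It remains to prove that $Q\geq0$ on tensors of type (II).

For any algebraic curvature tensor $R$, consider the symmetric bilinear form on $(\cE_x)^n$ given by
\[
W_R(\Psi,\Psi')=\sum_{i,j}\Big\la\Big(\Ric(R)_{ij}+\frac12\sum_{k,l}R_{ijkl}\bc_k\bc_l\Big)\Psi_j,\Psi'_i\Big\ra .
\]
Since $\xi_i$ is skew-adjoint and commutes with $\bc$, we have $\la Q(R)\psi,\psi\ra=W_R(\Psi,\Psi)$ for $\Psi_i=\xi_i\psi$. In the sum $\sum_{j,k,l}R_{ijkl}\bc_k\bc_l\bc_j$, the terms with $j,k,l$ distinct cancel by the first Bianchi identity. The terms with $j=l$ and those with $j=k$ each contribute $-\sum_k\Ric(R)_{ik}\bc_k$. So the tuple $(\bc_j\phi)_j$ lies in the kernel of $W_R$, and
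\begin{equation}\label{eq:QW}
\la Q(R)\psi,\psi\ra=W_R(\eta,\eta).
\end{equation}

Now let $R'$ be an algebraic curvature tensor with $R'\geq0$. Write $R'_{ikjl}=\sum_\alpha\omega^\alpha_{ik}\omega^\alpha_{jl}$. The Bianchi identity gives $R'_{ikjl}-R'_{iljk}=R'_{ijkl}$. Separating the terms with $k=l$, we find
\[
\begin{split}
0\leq\sum_\alpha\Big|\sum_{i,k}\omega^\alpha_{ik}\bc_k\eta_i\Big|^2
&=-\sum R'_{ikjl}\la\bc_k\bc_l\eta_j,\eta_i\ra\\
&=\sum\Ric(R')_{ij}\la\eta_j,\eta_i\ra-\frac12\sum R'_{ijkl}\la\bc_k\bc_l\eta_j,\eta_i\ra\\
&=2\sum\Ric(R')_{ij}\la\eta_j,\eta_i\ra-W_{R'}(\eta,\eta).
\end{split}
\]
If $R$ is of type (II), we apply this to $R'=\Lambda I-R$. By \eqref{eq:QI} and \eqref{eq:QW},
\[
\begin{split}
\la Q(R)\psi,\psi\ra&=n\Lambda|\eta|^2-W_{R'}(\eta,\eta)\\
&\geq\sum\big(2\Ric(R)_{ij}-(n-2)\Lambda\delta_{ij}\big)\la\eta_j,\eta_i\ra\geq0 .
\end{split}
\]
This proves the proposition.
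\end{proof}

\section{The equality case}\label{sec:equality}

From now on $R$ is the curvature tensor of $g_0$, and we write
\[
T=\Ric_{g_0},\qquad V_g=\scal_g-\tr_gT.
\]
The first lemma recovers the full equation from its trace. The variation of the first eigenvalue used here is a classical device, see \cite{KazdanWarner}.

\begin{lma}\label{lma:trace}
Suppose that for every metric $g$ on the closed manifold $M$ there is a non-zero section $\psi_g$ in the kernel of a Dirac operator with
\begin{equation}\label{eq:Z}
D^2=\nabla^*\nabla+\frac14(V_g+Z_g),\qquad Z_g\geq0 .
\end{equation}
If $g$ satisfies \eqref{eq:hyp}, then $\psi_g$ is parallel, $\la Z_g\psi_g,\psi_g\ra=0$ everywhere, and $\Ric_g=T$.
\end{lma}

\begin{proof}
For every metric $g$,
\[
0=\int_M4|\nabla\psi_g|^2+V_g|\psi_g|^2+\la Z_g\psi_g,\psi_g\ra\,d\mathrm{vol}_g .
\]
By Kato's inequality, the first eigenvalue $\lambda(g)$ of $-4\Delta_g+V_g$ is non-positive for every $g$. If $V_g\geq0$, then all three terms vanish. So $\psi_g$ is parallel and nowhere zero, and $V_g\equiv0$. Thus $g$ maximizes $\lambda$, and its first eigenfunction is constant. The eigenvalue is simple, so for every symmetric tensor $h$,
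\[
0=\mathrm{vol}(M,g)\frac{d}{dt}\Big|_{t=0}\lambda(g+th)
=\int_M\frac{d}{dt}\Big|_{t=0}V_{g+th}\,d\mathrm{vol}_g
=\int_M\la T-\Ric_g,h\ra_g\,d\mathrm{vol}_g .
\]
Hence $\Ric_g=T$.
\end{proof}

\begin{lma}\label{lma:rigid}
Let $n\geq3$ and $T>0$, and suppose that $R$ is strictly admissible at some point. Let $g$ be a metric with $\Ric_g=T$, and let $\cE$ be a twisted spinor bundle for $g$ and $E=(TM,g_0)$. If $\cE$ has a non-zero parallel section $\psi$ with $\la Q(R)\psi,\psi\ra\equiv0$, then $g$ is a constant multiple of $g_0$.
\end{lma}

\begin{proof}
Choose a connected open set $U$ on which $R$ is strictly admissible. By Proposition~\ref{prop:algebra}, $\eta=0$ on $U$. Identifying vectors and covectors by $g_0$, this says that
\begin{equation}\label{eq:conf}
\xi(\alpha)\psi=\bc(\alpha)\phi\qquad\text{for all }\alpha\in T^*U.
\end{equation}
Taking norms gives $|\alpha|_g|\psi|=|\alpha|_{g_0}|\phi|$. So $g=e^{2u}g_0$ on $U$ for a smooth function $u$.

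We claim that $u$ is constant. Fix $x\in U$, and let $\alpha$ be a local $1$-form of unit $g_0$-length with $\nabla^{g_0}\alpha=0$ at $x$. By \eqref{eq:conf} we have $\xi(\alpha)\bc(\alpha)\psi=-\phi$. Differentiating at $x$ yields
\[
\xi(\nabla^g_X\alpha)\,\bc(\alpha)\psi=-\nabla_X\phi .
\]
So, for fixed $X$, the length of
\[
\nabla^g_X\alpha=-du(X)\alpha-\alpha(X)\,du+\alpha(\nabla^{g_0}u)X^\flat
\]
does not depend on the unit covector $\alpha(x)$. Take a unit vector $X$ with $du(X)=0$. For $\alpha(x)=X^\flat$ the right side is $-du$. Since $n\geq3$, we can also take $\alpha(x)$ orthogonal to both $X^\flat$ and $du$, and then the right side is zero. This proves the claim. After scaling $g$, we have $g=g_0$ on $U$.

To conclude we use DeTurck's elliptic form of the equation \cite{DeTurck}. Since $T=\Ric_g$ is a metric, the contracted Bianchi identity reads
\[
\Gamma^k:=g^{ij}\Gamma^k_{ij}(g)=g^{ij}\Gamma^k_{ij}(T)
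\]
in any coordinate chart. Substitute the last expression in the standard formula
\[
(\Ric_g)_{ij}=-\frac12g^{kl}\partial_k\partial_lg_{ij}+\frac12\big(g_{ik}\partial_j\Gamma^k+g_{jk}\partial_i\Gamma^k\big)+q_{ij}(g,\partial g).
\]
We obtain a system $g^{kl}\partial_k\partial_lg_{ij}=\Phi_{ij}(x,g,\partial g)$, where $\Phi$ is smooth and depends only on $T$ and the chart. The metric $g_0$ solves the same system. Therefore $h=g-g_0$ locally satisfies
\[
|g^{kl}\partial_k\partial_lh|\leq C(|h|+|\partial h|).
\]
By Aronszajn's theorem \cite{Aronszajn}, a solution of such an inequality on a connected domain which vanishes on an open subset vanishes identically. Hence $g=g_0$ on $M$.
\end{proof}

\section{Uniqueness for the Ricci equation}

In this section we produce the harmonic sections required by Lemma~\ref{lma:trace} and prove the two theorems. We begin with the dimensions in which an index is available, where we follow \cite{GS2}.

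\begin{prop}\label{prop:index}
Let $(M^n,g_0)$ be closed and oriented, with $n\geq4$, $n\not\equiv3\pmod4$ and $T>0$. Suppose that $R$ is admissible everywhere and strictly admissible at some point. Then every metric satisfying \eqref{eq:hyp} is a constant multiple of $g_0$.
\end{prop}

\begin{proof}
Let $\cE$ be the real Clifford bundle of $(T^*M,g_0)$. Given a metric $g$, let $\beta:(T^*M,g)\to(T^*M,g_0)$ be the positive symmetric isometry, and write $\beta\nabla^g\beta^{-1}=\nabla^{g_0}+a$. Then
\[
\xi(\alpha)\psi=\beta(\alpha)\cdot\psi,\qquad\bc(\alpha)\psi=\psi\cdot\alpha,
\]
\[
\nabla_X\psi=\nabla^{g_0}_X\psi+\frac14\sum_{i,j}\la a_Xe^i,e^j\ra\,e^i\cdot e^j\cdot\psi
\]
make $\cE$ a twisted spinor bundle for $g$ and $E=(TM,g_0)$. No spin structure is needed. By \eqref{eq:lich} and Proposition~\ref{prop:algebra}, its Dirac operator $D_g$ satisfies \eqref{eq:Z} with $Z_g=Q(R)$. It exchanges the even and odd parts of $\cE$, and $D_{g_0}=d+d^*$.

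We first show that $M$ is a real homology sphere. Since $V_{g_0}=0$, every $g_0$-harmonic form $\psi$ is parallel and satisfies $\la Q(R)\psi,\psi\ra=0$. At a strictly admissible point we get $\eta=0$, so $e^i\cdot\psi\cdot e^i$ is independent of $i$. For a basis monomial $e^K$ of degree $q$, the product $e^i\cdot e^K\cdot e^i$ equals $(-1)^qe^K$ if $i\in K$, and $-(-1)^qe^K$ otherwise. Hence $\psi$ has components only in degrees $0$ and $n$.

The space of metrics is connected. If $n$ is even, the index of $D_g$ from even to odd sections is therefore $\chi(M)=2$. If $n\equiv1\pmod4$, right multiplication by the volume element of $g_0$ is parallel, odd, orthogonal and of square $-1$, and it commutes with $D_g$. Its composition with $D_g$ is a real skew-adjoint elliptic operator on even sections. The parity of the dimension of the kernel of such an operator is a homotopy invariant. At $g_0$ this dimension is $\sum_jb_{2j}(M)=1$.

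In both cases $\ker D_g\neq0$ for every $g$. The result follows from Lemmas~\ref{lma:trace} and~\ref{lma:rigid}.
\end{proof}

For the remaining dimensions we use the bundle $E=TM\oplus\mathbb{R}e$, where $TM$ carries $g_0$ and $e$ is a unit section orthogonal to it. Given a symmetric Codazzi tensor $A$, define a metric connection on $E$ by
\[
\nabla^A_XY=\nabla^{g_0}_XY-\la AX,Y\ra e,\qquad\nabla^A_Xe=AX .
\]
Its curvature annihilates $e$ and equals $R-R_A$ on $TM$, where
\[
(R_A)_{ijkl}=A_{ik}A_{jl}-A_{il}A_{jk}.
\]
For a unit section $\nu$ of $E$, let $\deg(e,\nu)$ be the relative Euler number of $E$ over $M\times[0,1]$, with respect to the sections $e$ on $M\times\{0\}$ and $\nu$ on $M\times\{1\}$. It is the signed count of zeros of $(1-t)e+t\nu$ when these are non-degenerate.

\begin{lma}\label{lma:section}
Suppose that $(M,g_0)$ is closed and oriented with sectional curvature at least $1$, and that the injectivity radius $L$ at some point $p$ exceeds $\pi/2$. Then $E$ has a smooth unit section $\nu$ such that
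\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $|\nabla^{\mathrm{Id}}_X\nu|\leq|X|_{g_0}$ for all $X\in TM$;
\item[(ii)] $\nabla^{\mathrm{Id}}\nu=0$ at $p$;
\item[(iii)] $\deg(e,\nu)=\pm1$.
\end{enumerate}
\end{lma}

\begin{proof}
We have $\pi/2<L\leq\pi$. Choose a smooth function $\theta:[0,L]\to[0,\pi]$ with $\theta(r)=r$ near $0$, $\theta=\pi$ near $L$, and $0\leq\theta'\leq2$. With $r=d_{g_0}(p,\cdot)$, put
\[
\nu=\sin\theta(r)\,\nabla r-\cos\theta(r)\,e
\]
on $B(p,L)$, and $\nu=e$ elsewhere. This section is smooth, because $\sin r\,\nabla r=-\nabla\cos r$. The section $(1-t)e+t\nu$ vanishes only at $(p,\frac12)$. In normal coordinates $x$ its linear part there is $\frac12x+(1-2t)e$, which proves (iii).

For $0<r<L$ and $X\perp\nabla r$ we compute
\begin{equation}\label{eq:dnu}
\begin{split}
\nabla^{\mathrm{Id}}_{\nabla r}\nu&=(\theta'-1)(\cos\theta\,\nabla r+\sin\theta\,e),\\
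\nabla^{\mathrm{Id}}_X\nu&=\sin\theta\,\nabla^{g_0}_X\nabla r-\cos\theta\,X .
\end{split}
\end{equation}
Letting $r\to0$ gives (ii). The two vectors in \eqref{eq:dnu} are orthogonal, and the first has length at most $1$. So for (i) it suffices to show that $|k\sin\theta-\cos\theta|\leq1$ for each eigenvalue $k$ of $\nabla^2r$ on $(\nabla r)^\perp$. We may assume that $0<\theta<\pi$.

Hessian comparison gives $k\leq\cot r$. For a lower bound, extend the radial geodesic to a point $q$ at distance $L'\in(r,L)$ from $p$. The function $r+d_{g_0}(q,\cdot)$ is smooth near the interior of this segment and attains its minimum there. Hessian comparison for $d_{g_0}(q,\cdot)$ then gives $k\geq-\cot(L'-r)$, and we let $L'\to L$. Since $\theta'\leq2$, we have $\theta/2\leq r$ and $(\pi-\theta)/2\leq L-r$. Hence
\[
-\tan\frac\theta2\leq k\leq\cot\frac\theta2,
\]
which is equivalent to $|k\sin\theta-\cos\theta|\leq1$.
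\end{proof}

\begin{prop}\label{prop:odd}
Let $(M^n,g_0)$ be closed, with $n\geq3$ odd. Suppose that one of the following holds:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(a)] $R-I$ is admissible, the sectional curvature is at least $1$, and the injectivity radius at some point $p$ exceeds $\pi/2$;
\item[(b)] $(M,g_0)$ bounds a convex body in $\mathbb{R}^{n+1}$ and $T>0$.
\end{enumerate}
Then every metric satisfying \eqref{eq:hyp} is a constant multiple of $g_0$.
\end{prop}

\begin{proof}
In case (a) the diameter exceeds $\pi/2$, so $M$ is homeomorphic to a sphere by the Grove--Shiohama theorem \cite{GroveShiohama}. Thus $M$ and $E$ are spin in both cases. In case (a), $R$ is strictly admissible everywhere. In case (b) the Gauss equation gives
\[
R=\sum_{i<j}\kappa_i\kappa_j(e_i\wedge e_j)\otimes(e_i\wedge e_j),
\]
where $\kappa_i\geq0$ are the principal curvatures. So $R$ is admissible, and it is strictly admissible at a point farthest from the origin, where all $\kappa_i$ are positive.

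Let $g$ be an arbitrary metric and $\cE=S_g\otimes S_E$.

\medskip

\noindent{\it Claim.} There is a piecewise smooth path of metric connections $\nabla^{(t)}$ on $E$, with curvatures $F_t$, which has the following properties. It starts at $t=0$ with $\nabla^{g_0}\oplus d$. Its final connection has a parallel unit section $\nu$ with $\deg(e,\nu)=\pm1$. The endomorphism
\[
Z_t=\tr_gT-\cF(F_t)
\]
is non-negative for all $t$, and for each $t>0$ it is positive definite at some point.

\begin{proof}[Proof of Claim]
Let $A=\mathrm{Id}$ in case (a), and let $A$ be the shape operator in case (b). In both cases $R_A$ and $R-R_A$ are admissible and $\Ric(R_A)>0$. For $t\in[0,1]$ we take $\nabla^{(t)}=\nabla^{tA}$. Then
\begin{equation}\label{eq:Zt}
Z_t=Q(R-R_A)+(1-t^2)Q(R_A)+t^2\tr_g\Ric(R_A)\geq t^2\tr_g\Ric(R_A).
\end{equation}

In case (b), $\nabla^A$ is the flat connection of $\mathbb{R}^{n+1}$ along $M$, with $e$ the outer normal. We stop at $t=1$ and let $\nu$ be a constant unit vector. Up to sign, $\deg(e,\nu)$ is the degree of the Gauss map, which is $1$.

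In case (a), let $\nu$ be given by Lemma~\ref{lma:section}. Put $b(X)=\nabla^{\mathrm{Id}}_X\nu$ and
\[
a_Xv=\la v,b(X)\ra\nu-\la v,\nu\ra b(X).
\]
We continue the path by $\nabla^{(1+s)}=\nabla^{\mathrm{Id}}+sa$ for $s\in[0,1]$. Then $\nu$ is parallel for $\nabla^{(2)}$. If $\sigma$ denotes the reflection of $E$ in $\nu^\perp$, we have $\sigma\circ\nabla^{\mathrm{Id}}\circ\sigma=\nabla^{\mathrm{Id}}+2a$. The formula for the curvature of a convex combination of two connections gives
\begin{equation}\label{eq:Fs}
F_{1+s}=\Big(1-\frac s2\Big)F_1+\frac s2\,\sigma F_1\sigma+s(2-s)G,
\end{equation}
where
\[
G(X,Y)v=-[a_X,a_Y]v=\la b(Y),v\ra b(X)-\la b(X),v\ra b(Y).
\]

By \eqref{eq:Zt} at $t=1$,
\[
\cF(F_1)\leq\tr_gT-(n-1)\tr_gg_0 .
\]
The same bound holds for $\cF(\sigma F_1\sigma)=\bc(\nu)\cF(F_1)\bc(\nu)^{-1}$. To estimate $\cF(G)$, we note that the definition of $\cF$ may be evaluated in any frame of $TM$ and its dual coframe. Choose a $g$-orthonormal frame $\{f_i\}$ such that the vectors $b(f_i)$ are orthogonal, and let $\mu_i=|b(f_i)|$. Then
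\[
\cF(G)=\sum_{i\neq j}\xi(f^i)\xi(f^j)\,\bc(b(f_i))\,\bc(b(f_j))\leq\sum_{i\neq j}\mu_i\mu_j\leq(n-1)\sum_i\mu_i^2 .
\]
Since $0\leq s(2-s)\leq1$, \eqref{eq:Fs} yields
\[
Z_{1+s}\geq(n-1)\sum_i\big(|f_i|_{g_0}^2-|b(f_i)|^2\big).
\]
By Lemma~\ref{lma:section}, this is non-negative on $M$ and positive at $p$. The claim follows.
\end{proof}

By Proposition~\ref{prop:sf}, for every metric $g$ there is some $t$ for which the Dirac operator twisted by $\nabla^{(t)}$ has a non-zero harmonic section $\psi$. Thus Lemma~\ref{lma:trace} applies. If $g$ satisfies \eqref{eq:hyp}, then $\Ric_g=T$, the section $\psi$ is parallel, and $\la Z_t\psi,\psi\ra\equiv0$. As $\psi$ is nowhere zero, the claim forces $t=0$. There $Z_0=Q(R)$, and $\cE$ is a twisted spinor bundle for $g$ and $(TM,g_0)$. Lemma~\ref{lma:rigid} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case $T>0$. For (a), this follows from $(n-1)\Lambda g_0\geq T>\frac{n-2}2\Lambda g_0$, which forces $\Lambda>0$. By Myers' theorem we may pass to the universal cover and assume that $M$ is simply connected. We may also rescale $g_0$, since this does not change $T$.

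In case (a), $R-\e I$ is of type (II) for small $\e>0$, and Proposition~\ref{prop:index} applies.

Case (b) is contained in (a) when $n$ is even. When $n$ is odd, we rescale so that the eigenvalues of $R$ lie in $[\frac58K,K]$, where $K<4$ is close to $4$. Then $R-I\leq(K-1)I$ and
\[
\Ric(R-I)\geq(n-1)\Big(\frac58K-1\Big)g_0\geq\frac{n-2}{2}(K-1)g_0,
\]
because the last inequality is strict at $K=4$. So $R-I$ is of type (II), and the sectional curvature lies in $[1,K]$. In case (c) we again rescale so that the sectional curvature lies in $[1,K]$ with $K<4$. Every bivector in dimension three is decomposable, so $R-I$ is non-negative and is a sum of tensors of type (I). In both cases $M$ is simply connected and strictly $1/4$-pinched. By Klingenberg's theorem \cite{Klingenberg}, its injectivity radius is at least $\pi/\sqrt K>\pi/2$. Thus Proposition~\ref{prop:odd}(a) applies.

In case (d), choose $\e>0$ with $R'=R-\e I\geq0$, and let $B$ be the non-negative square root of $R'$ at a given point. The Bianchi identity says that $\tr(R'*)=0$, where $*$ is the Hodge star on $\Lambda^2$. So $B*B$ is symmetric and trace-free, and it has zero diagonal in some orthonormal basis $\{v_\alpha\}$. The bivectors $\omega_\alpha=Bv_\alpha$ satisfy $\omega_\alpha\wedge\omega_\alpha=0$ and are therefore decomposable. Hence $R'=\sum_\alpha\omega_\alpha\otimes\omega_\alpha$ is admissible, and Proposition~\ref{prop:index} applies.

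In case (e) we use Proposition~\ref{prop:odd}(b) if $n$ is odd. If $n$ is even, the Gauss equation shows as before that $R$ is admissible everywhere and strictly admissible somewhere, and we use Proposition~\ref{prop:index}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kahler}]
Let $n=2m$ and let $\rho$ be the Ricci form of $g_0$. For an arbitrary metric $g$, let $D$ be the Dirac operator of the spin$^c$ structure defined by $J$. We equip its determinant line bundle $K_M^{-1}$ with the Chern connection of $g_0$. The index of $D$ is the Todd genus, which equals $1$ by the Kodaira vanishing theorem. So there is a harmonic spinor $\psi\neq0$. By \cite[Appendix D]{LM},
\[
D^2=\nabla^*\nabla+\frac14\scal_g-\frac{\sqrt{-1}}2\,\xi(\rho),
\]
where $\xi(\alpha\wedge\beta)=\frac12[\xi(\alpha),\xi(\beta)]$.

Since $T>0$, at each point there is a basis $\theta^a=\alpha^a+\sqrt{-1}\beta^a$ of $\Lambda^{1,0}$ with
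\[
T=\sum_a(\alpha^a\otimes\alpha^a+\beta^a\otimes\beta^a),\qquad\rho=\sum_a\alpha^a\wedge\beta^a .
\]
Extending $\xi$ complex linearly, we have
\[
\xi(\theta^a)^*\xi(\theta^a)=|\alpha^a|_g^2+|\beta^a|_g^2-2\sqrt{-1}\,\xi(\alpha^a\wedge\beta^a).
\]
So \eqref{eq:Z} holds with $Z_g=\sum_a\xi(\theta^a)^*\xi(\theta^a)$.

If $g$ satisfies \eqref{eq:hyp}, then Lemma~\ref{lma:trace} shows that $\Ric_g=T$, that $\psi$ is parallel, and that $\Lambda^{1,0}$ is contained in
\[
N=\{\theta\in T^*M\otimes\mathbb{C}:\xi(\theta)\psi=0\}.
\]
By the Clifford relation, $N$ is isotropic for the complex bilinear extension of $g$. It therefore has dimension at most $m$, and $N=\Lambda^{1,0}$. In particular $g$ is Hermitian with respect to $J$. Since $\psi$ is parallel, $\nabla^g$ preserves $N$, which means that $\nabla^gJ=0$.

Finally, $\rho$ represents $2\pi c_1(M)$. By the Calabi--Yau theorem \cite{Yau}, each K\"ahler class contains exactly one K\"ahler metric with Ricci form $\rho$. As $H^{0,2}(M)=0$, the K\"ahler classes form an open cone in $H^2(M,\mathbb{R})$. This proves the remaining assertions.
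\end{proof}

\appendix

\section{Spectral flow and the relative Euler number}

We record the consequence of the Atiyah--Patodi--Singer theorem which was used in Proposition~\ref{prop:odd}.

\begin{prop}\label{prop:sf}
Let $(M^n,g)$ be a closed spin manifold of odd dimension, and let $E$ be a Euclidean spin bundle of rank $n+1$. Consider a piecewise smooth path of metric connections on $E$. Suppose that its initial and final connections have parallel unit sections $e$ and $\nu$ respectively, with $\deg(e,\nu)\neq0$. Then for some connection on the path, the Dirac operator on $S_g\otimes S_E$ has non-trivial kernel.
\end{prop}

\begin{proof}
After reparametrizing, the path is smooth on $[0,1]$ and constant near the ends. It defines a connection $\widetilde\nabla$ on $E$ over $M\times[0,1]$. The Dirac operators split as $D_t=D_t^+\oplus D_t^-$ according to $S_E=S_E^+\oplus S_E^-$. By \cite{APS}, for a suitable orientation their spectral flows are
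\[
\mathrm{sf}(D^\pm_t)=\int_{M\times[0,1]}\widehat A(M,g)\,\mathrm{ch}(S_E^\pm,\widetilde\nabla)+\bar\eta(D_1^\pm)-\bar\eta(D_0^\pm),
\]
where $\bar\eta$ is the reduced eta invariant. Clifford multiplication by $e$ intertwines $D_0^+$ and $D_0^-$, and multiplication by $\nu$ intertwines $D_1^+$ and $D_1^-$. So the eta invariants cancel when we subtract the two formulas.

Up to sign, the form $\mathrm{ch}(S_E^+)-\mathrm{ch}(S_E^-)$ is the product of the Euler form of $\widetilde\nabla$ with $\widehat A(E)^{-1}$, see \cite[Section III.11]{LM}. The Euler form already has top degree. Since $e$ and $\nu$ are parallel near the two ends, the boundary terms in the Gauss--Bonnet--Chern formula vanish, and its integral is the relative Euler number. Hence
\[
\mathrm{sf}(D_t^+)-\mathrm{sf}(D_t^-)=\pm\deg(e,\nu)\neq0,
\]
and some $D_t$ is not invertible.
\end{proof}

\end{document}
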